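\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{defn}{Definition}[section]
\newcommand{\SB}{\mathscr{B}^{\star}}
\newcommand{\SH}{\mathscr{H}}
\newcommand{\SQ}{\mathscr{Q}}
\newcommand{\SZ}{\mathscr{Z}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\BE}{\mathbf{E}}
\newcommand{\BX}{\mathbf{X}}
\newcommand{\BU}{\mathbf{U}}
\newcommand{\BD}{\mathbf{D}}
\newcommand{\BM}{\mathbf{M}}
\newcommand{\BR}{\mathbf{R}}
\newcommand{\nd}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[The Phillips--Sarnak Condition for Most Maass Forms]{The Phillips--Sarnak Condition for Most Maass Forms of Large Prime Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
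A Maass newform $f$ on $\Gamma_0(q)$, of eigenvalue $1/4+t_f^2$, satisfies the dissolving condition of Phillips and Sarnak if $L(1/2+it_f,Q\otimes f)\neq 0$ for some cusp form $Q$ of weight $4$. Luo proved that a positive proportion of the cusp forms do so. In this paper, we show for primes $q\geqslant 5$ that the proportion is at least
$$1-\frac{66}{q-3},$$
so that it tends to $100\%$ with the level. More generally, the special values attached to $K$ newforms of a given weight vanish simultaneously for at most a proportion $O(1/(\mu K))$ of the $f$ with $|t_f-T|\leqslant T^{\mu}$, for any $0<\mu<1$. The proof rests on the asymptotic orthogonality of the mollified values for distinct $Q$.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Fix a prime $q$. Let $\SB$ be a complete orthonormal system of Hecke--Maass newforms on $\Gamma_0(q)\backslash\mathbf{H}$ with eigenvalue $s_f(1-s_f)$, where $s_f=1/2+it_f$ and $t_f>0$. Write
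\[
f(x+iy)=\sqrt{y}\sum_{n\neq0}\rho_f(n)K_{it_f}(2\pi|n|y)e(nx),
\]
and put $\lambda_f(n)=\rho_f(n)/\rho_f(1)$ and $\omega_f=|\rho_f(1)|^2/\cosh\pi t_f$. If $N_q(T)$ counts all the cusp forms on $\Gamma_0(q)$, new or old, up to height $T$, then Selberg's Weyl law (see \cite[Chapter 11]{Iw-Spectral}) gives
\begin{equation}\label{eq:Weyl}
\begin{split}
N_q(T)&=\frac{q+1}{12}T^2+O(T\log T),\\
\#\{f\in\SB:t_f\leqslant T\}&=\frac{q-1}{12}T^2+O(T\log T).
\end{split}
\end{equation}

For even $k\geqslant2$, let $\SH_k$ be the set of holomorphic newforms $Q$ of weight $k$ on $\Gamma_0(q)$, with normalized Hecke eigenvalues $\lambda_Q(n)$. The Rankin--Selberg $L$-function is the entire function given for large $\mathrm{Re}(s)$ by
\[
L(s,Q\otimes f)=Z_{Q,f}(s)\sum_{(n,q)=1}\frac{\lambda_Q(n)\lambda_f(n)}{n^s},
\]
where
\[
Z_{Q,f}(s)=\frac{(1-q^{-2s})\zeta(2s)}{(1-\varsigma q^{-s})(1-\varsigma q^{-1-s})},\qquad \varsigma=q\lambda_Q(q)\lambda_f(q)=\pm1.
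\]

The cusp forms of weight $4$ are the directions in which $\Gamma_0(q)$ may be deformed in its Teichm\"uller space. Phillips and Sarnak \cite{PS-1,PS-2} showed that a form $f$ with simple eigenvalue is dissolved by deformation as soon as
\begin{equation}\label{eq:PS}
L(s_f,Q\otimes f)\neq0\quad\text{for some }Q\in\SH_4.
\end{equation}
They conjectured that a generic group has very few cusp forms, and one expects accordingly that \eqref{eq:PS} holds for almost all $f$. Luo \cite{Luo-Annals} proved it for a positive proportion.

Our aim is to show that this proportion approaches $1$ as $q$ grows. For $\SQ\subset\SH_k$, set
\[
\SZ(\SQ)=\{f\in\SB: L(s_f,Q\otimes f)=0\text{ for every }Q\in\SQ\}.
\]

\begin{theorem}\label{thm:main}
Let $0<\mu\leqslant1$, and let $\SQ\subset\SH_k$ have $K\geqslant1$ elements. If $T$ is large in terms of $q$, $k$, $\mu$, and $T^{\mu}/3\leqslant H\leqslant T/3$, then
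\[
\#\{f\in\SZ(\SQ):|t_f-T|\leqslant H\}\leqslant\frac{16}{\mu K}\cdot\frac{qHT}{3}.
\]
\end{theorem}

For comparison, the interval contains asymptotically $(q-1)HT/3$ newforms.

\begin{coro}\label{cor:PS}
For every prime $q\geqslant5$,
\[
\liminf_{T\to\infty}\frac{\#\{f\in\SB:t_f\leqslant T,\ f\text{ satisfies \eqref{eq:PS}}\}}{N_q(T)}\geqslant1-\frac{66}{q-3}.
\]
Moreover, for Lebesgue almost every $Q(z)=\sum a_Q(n)n^{3/2}e(nz)$ in $S_4(\Gamma_0(q))$, the convolution $\sum a_Q(n)\lambda_f(n)n^{-s}$ is non-zero at $s=s_f$ for all $f$ satisfying \eqref{eq:PS}.
\end{coro}

\begin{coro}\label{cor:single}
Let $T$ and $H$ be as in Theorem \ref{thm:main}. For each $Q\in\SH_k$, with fewer than $64/\mu$ exceptions, we have $L(s_f,Q\otimes f)\neq0$ for at least a proportion $\mu/131$ of the $f\in\SB$ with $|t_f-T|\leqslant H$. The exceptions may depend on $T$ and $H$.
\end{coro}

\subsection{Previous Results: Non-vanishing for a Single Form $Q$}

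Deshouillers and Iwaniec \cite{DI} proved that there are infinitely many non-zero special values. Luo found $\gg T^{2-\ve}$ of them with $t_f\leqslant T$ in \cite{Luo-Duke}, and then $\gg T^2$ in \cite{Luo-Annals}. For $f$ of full level, Qi \cite{Qi-RS} obtained the proportion $\gamma(Q)/11$, where $\gamma(Q)$ is an Euler product, as well as a positive proportion on intervals of length $T^{\mu}$ for $\mu>3/4$.

The underlying mean values, of sums of $\lambda_f(n)n^{-it_f}$, have been studied in their own right. See \cite{Luo-LS,Young}, and for recent work \cite{Qi-Qiao,LLi}.

\subsection{Remarks}

The bound in Corollary \ref{cor:PS} is positive for $q\geqslant71$. It exceeds $1/2$ for $q\geqslant137$, and $99\%$ for $q>6603$. We do not reach density one for any fixed $q$. Also, the simplicity of the newform spectrum is still conjectural, so the conclusion that all these forms dissolve is conditional, as it is in \cite{Luo-Annals}. The three statements above are unconditional.

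Our argument runs as follows. After mollification, each special value fluctuates about $1$ with bounded variance. The fluctuations for distinct $Q$ are uncorrelated, so the average over $\SQ$ is rarely far from $1$, while on $\SZ(\SQ)$ it vanishes. Furthermore, the phase in the functional equation depends on $Q$ only through the sign of $\lambda_Q(q)$. It may therefore be taken outside the sum over $Q$, and is never averaged over $f$. This is what allows $\mu$ to be arbitrarily small.

The statistical independence of distinct $L$-functions is a theme of Selberg and of Bombieri and Hejhal \cite{BH}. We evaluate the mollified Euler products by the Fourier method of \cite[Appendix D]{GT}, and we remove the harmonic weight in the spirit of Kowalski and Michel \cite{KM}.

\subsection{The Mean Value Theorem}\label{sec:mean}

Fix $0<\mu<1$. Let $T$ be large and $T^{\mu}/2\leqslant\varPi\leqslant2T^{\mu}$. Put
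\[
\CL=\log T,\qquad \phi(t)=\exp\big(-(t-T)^2/\varPi^2\big).
\]

\begin{defn}
For a function $F$ on $\SB$, let
\[
\|F\|^2=\frac{\pi^{3/2}}{2\varPi T}\sum_{\substack{f\in\SB\\|t_f-T|\leqslant T/2}}\omega_f\phi(t_f)|F(f)|^2.
\]
\end{defn}

\begin{defn}
Let $\nu_{Q,f}(m)$ be the Dirichlet inverse of $\lambda_Q(m)\lambda_f(m)$. For $a,b\in C_c^\infty(\mathbb{R})$, define the following functions of $f$:
\begin{align*}
D_Q(a)&=\sum_{(n,q)=1}\frac{\lambda_Q(n)\lambda_f(n)}{n^{s_f}}\,a\Big(\frac{\log n}{\CL}\Big),\\
M_Q(b)&=\sum_{(m,q)=1}\frac{\nu_{Q,f}(m)}{m^{s_f}}\,b\Big(\frac{\log m}{\CL}\Big).
\end{align*}
Write $a_\tau(x)=a(x)e^{-i\tau x}$ for real $\tau$, and
\[
V(a,b)=\int_0^\infty\!\!\int_0^\infty|a'(x)b(y)-a(x)b'(y)|^2\,\nd x\,\nd y.
\]
\end{defn}

\begin{defn}\label{defn:model}
For the primes $p\neq q$, let $\BX(p)$ and $\BU(p)$ be independent random variables, with $\BX(p)$ Sato--Tate distributed on $[-2,2]$ and $\BU(p)$ uniform on the unit circle. Extend $\BX$ to the positive integers prime to $q$ by the Hecke relations, and $\BU$ to the positive rationals prime to $q$ by complete multiplicativity. The products $\BX(n)\BU(\xi)$ are then orthonormal.

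If $\Omega$ is a real polynomial in finitely many variables indexed by primes $p\neq q$, we regard it both as a function of $f$, evaluated at the $\lambda_f(p)$, and as a random variable, evaluated at the $\BX(p)$.
\end{defn}

\begin{theorem}\label{thm:mean}
Let $\eta,\delta>0$ satisfy $\eta+2\delta<\mu$. Let $a,b\in C_c^\infty(\mathbb{R})$ be real, with
\[
a(0)=b(0)=1,\qquad a(x)=0\ \ (x\geqslant1+\eta),\qquad b(y)=0\ \ (y\geqslant\delta).
\]
Fix $\Omega$, and let $\SQ\subset\SH_k$ have $K$ elements. Then, as $T\to\infty$,
\begin{align}
\Big\|\Omega\sum_{Q\in\SQ}\big(D_Q(a)M_Q(b)-1\big)\Big\|^2&\leqslant K\,V(a,b)\,\BE\,\Omega^2+o(1),\label{eq:mean1}\\
\Big\|\Omega\sum_{Q\in\SQ}D_Q(a)\overline{M_Q(b)}\Big\|^2&\leqslant K\,(1+V(a,b))\,\BE\,\Omega^2+o(1).\label{eq:mean2}
\end{align}
Moreover, there is an absolute constant $B$ such that, for all real $\tau$,
\begin{equation}\label{eq:mean3}
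\|\Omega D_Q(a_\tau)M_Q(b)\|\ll(1+|\tau|)^{B}.
\end{equation}
\end{theorem}

Throughout, $\ve>0$ is arbitrarily small and $A$ is arbitrarily large. Implied constants and the rates in $o(1)$ may depend on all the fixed data, including $q$, $k$, $\mu$, $a$, $b$, $\Omega$, $\ve$, and $A$.

\section{Proof of Theorem \ref{thm:main}: Counting the Common Zeros}

In this section we take Theorem \ref{thm:mean} for granted. The standard facts that we use are listed in \S\ref{sec:prelim}.

\subsection{Preparation: Two Approximations}

The first is an approximate functional equation whose cutoff is smooth on the scale of $\log n/\CL$.

\begin{lem}\label{lem:AFE}
Let $0<\eta<1$. Let $g$ be real, even, smooth, and compactly supported in $(-\eta,\eta)$, with $\int g=1$. Let $a\in C_c^\infty(\mathbb{R})$ be real, with
\[
a(x)=\int_{x-1}^\infty g(u)\,\nd u\qquad(x\geqslant0).
\]
There is a real $a^\flat\in C_c^\infty(\mathbb{R})$, with $a^\flat(0)=1$ and $a^\flat(x)=0$ for $x\geqslant1+\eta$, such that for $|t_f-T|\leqslant T/2$ we have
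\[
\frac{L(s_f,Q\otimes f)}{Z_{Q,f}(s_f)}=D_Q(a)+\epsilon_{Q,f}\overline{D_Q(a)}+O\bigg(T^{-A}+\CL^{-1/4}\!\int_{-\infty}^\infty\frac{|D_Q(a^\flat_\tau)|}{(1+|\tau|)^A}\nd\tau\bigg).
\]
Here $|\epsilon_{Q,f}|=1$, and $\epsilon_{Q,f}$ depends on $Q\in\SH_k$ only through the sign of $\lambda_Q(q)$.
\end{lem}

\begin{proof}
Abbreviate $L(s)=L(s,Q\otimes f)$ and $Z(s)=Z_{Q,f}(s)$. Choose $\eta_0<\eta_1<\eta$ with $g$ supported in $[-\eta_0,\eta_0]$. The function $G(w)=\int g(u)T^{uw}\nd u$ is even and entire, with $G(0)=1$. By partial integration,
\[
G(w)\ll T^{\eta_0|\mathrm{Re}(w)|}(1+|w|\CL)^{-A}.
\]
Apply Cauchy's theorem to $L(s_f+w)T^wG(w)/w$, and use the functional equation \eqref{eq:FE} on the line $\mathrm{Re}(w)=-2$. This gives
\[
L(s_f)=\frac1{2\pi i}\int_{(2)}\big(L(s_f+w)+\gamma(s_f-w)T^{-2w}L(\bar s_f+w)\big)T^wG(w)\frac{\nd w}{w}.
\]
By \eqref{eq:gamma} and Stirling's formula, $\gamma(s_f-w)T^{-2w}$ is holomorphic for $\mathrm{Re}(w)\geqslant0$, and it is $O((1+|w|)^{4\mathrm{Re}(w)})$ in any fixed vertical strip there.

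Let $\chi\in C_c^\infty(\mathbb{R})$ be real, equal to $1$ on $[0,1+\eta_1]$, and zero from $1+\eta$ on. Factor out $Z(s_f+w)$ and $Z(\bar s_f+w)$, and insert $\chi(\log n/\CL)$ in the two remaining series. This affects only $n>T^{1+\eta_1}$, so on moving the contour far to the right we see that the error is $O(T^{-A})$. Now move the contour to $w=(1+i\tau)/\CL$, and put $a^\flat(x)=\chi(x)e^{-x}$. Since $1/Z(s_f)\ll\CL$ by \eqref{eq:zeta}, we obtain, up to $O(T^{-A})$,
\[
\frac{L(s_f)}{Z(s_f)}=\frac1{2\pi i}\int_{(1/\CL)}\Big(R_+(w)D_Q(a^\flat_\tau)+\epsilon_{Q,f}R_-(w)\overline{D_Q(a^\flat_{-\tau})}\Big)T^wG(w)\frac{\nd w}{w},
\]
where
\[
\epsilon_{Q,f}=\frac{\gamma(s_f)Z(\bar s_f)}{Z(s_f)},\quad R_+(w)=\frac{Z(s_f+w)}{Z(s_f)},\quad R_-(w)=\frac{Z(\bar s_f+w)\gamma(s_f-w)}{Z(\bar s_f)\gamma(s_f)T^{2w}}.
\]
The number $\epsilon_{Q,f}$ has the stated properties, because $\gamma$ does not depend on $Q$.

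If $|\tau|\leqslant\CL^{1/4}$, then \eqref{eq:zeta} and Stirling's formula give $R_\pm'/R_\pm\ll\CL^{3/4}$ on the segment from $0$ to $w$. For every $\tau$ we have trivially $R_\pm(w)\ll\CL^2(1+|\tau|)$. Thus in all cases
\[
R_\pm(w)=1+O\big(\CL^{-1/4}(1+|\tau|)^{10}\big).
\]
The $O$-term produces the error in the lemma. The term $1$ produces the two main terms, since $\chi a=a$ on $[0,\infty)$ and
\[
\frac1{2\pi i}\int_{(1/\CL)}(T/n)^wG(w)\frac{\nd w}{w}=a\Big(\frac{\log n}{\CL}\Big).\qedhere
\]
\end{proof}

The second approximation will remove the harmonic weight. It is proved in \S\ref{sec:weight}.

\begin{lem}\label{lem:weight}
We have $\|1\|\leqslant1+o(1)$. For every $\ve>0$ there is a polynomial $\Omega$ such that
\[
\BE\,\Omega^2\leqslant1+\ve,\qquad\Big\|\frac{12}{\pi^2q\,\omega_f}-\Omega^2\Big\|\leqslant2\ve+o(1).
\]
\end{lem}

\subsection{Setup}

Keep the notation of \S\ref{sec:mean}. We first prove a smooth form of Theorem \ref{thm:main}.

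\begin{theorem}\label{thm:smooth}
For large $T$,
\[
\sum_{f\in\SZ(\SQ)}\phi(t_f)\leqslant\frac{15.95}{\mu K}\cdot\frac{q\sqrt{\pi}\varPi T}{6}.
\]
\end{theorem}

To choose $a$ and $b$, note that $a(0)=b(0)=1$ implies
\[
V(a,b)=\int_0^\infty\! a'^2\int_0^\infty\! b^2+\int_0^\infty\! a^2\int_0^\infty\! b'^2-\frac12.
\]
If $g$ were constant on $[-\eta,\eta]$ and $b(y)=\max\{1-y/\delta,0\}$, this would equal
\[
\frac{\delta}{6\eta}+\frac{1-\eta/3}{\delta}-\frac12.
\]
At $\eta=\mu/5$ and $\delta=2\mu/5$ its value is $V_0=5/(2\mu)-1/3$, and for $0<\mu\leqslant1$,
\[
\mu\big(\sqrt{V_0}+\sqrt{2+2V_0}\big)^2=\frac{15}2+\mu+2\sqrt{\frac{25}2+\frac{5\mu}3-\frac{4\mu^2}9}<15.91.
\]
Take $\eta$ and $\delta$ slightly smaller, and approximate $g$ and $b'$ in $L^2$ by smooth functions. We obtain $a$ and $b$, admissible in both Lemma \ref{lem:AFE} and Theorem \ref{thm:mean}, for which $V=V(a,b)$ satisfies
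\begin{equation}\label{eq:V}
\big(\sqrt{V}+\sqrt{2+2V}\big)^2\leqslant15.92/\mu.
\end{equation}

\subsection{Proof of Theorem \ref{thm:smooth}}

Write $D_Q=D_Q(a)$ and $M_Q=M_Q(b)$, and take $\Omega$ from Lemma \ref{lem:weight}. Split $\SQ$ into $\SQ_+$ and $\SQ_-$, of sizes $K_+$ and $K_-$, according to the sign of $\lambda_Q(q)$.

Let $f\in\SZ(\SQ)$ with $|t_f-T|\leqslant T/2$. Multiply the formula of Lemma \ref{lem:AFE} by $M_Q$ and sum over $\SQ$. The left side vanishes, and $\epsilon_{Q,f}$ is constant on each of $\SQ_\pm$. Hence
\[
K\leqslant\Big|\sum_{Q\in\SQ}(D_QM_Q-1)\Big|+\sum_\pm\Big|\sum_{Q\in\SQ_\pm}D_Q\overline{M_Q}\Big|+E(f),
\]
where $E(f)$ collects the error terms. Minkowski's inequality and \eqref{eq:mean3} give $\|\Omega E\|\ll\CL^{-1/4}$.

Let $\mathbf{1}_{\SZ}$ be the indicator function of $\SZ(\SQ)$. We multiply the last display by $|\Omega|\mathbf{1}_{\SZ}$ and take norms. By \eqref{eq:mean1}, \eqref{eq:mean2}, and $\sqrt{K_+}+\sqrt{K_-}\leqslant\sqrt{2K}$,
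\[
K\|\Omega\mathbf{1}_{\SZ}\|\leqslant\sqrt{K(1+\ve)}\big(\sqrt{V}+\sqrt{2+2V}\big)+o(1).
\]
On the other hand, the forms with $|t_f-T|>T/2$ contribute negligibly by \eqref{eq:Weyl}. So Lemma \ref{lem:weight} and the Cauchy--Schwarz inequality give
\[
\sum_{f\in\SZ(\SQ)}\phi(t_f)\leqslant\frac{\pi^2q}{12}\cdot\frac{2\varPi T}{\pi^{3/2}}\big(\|\Omega\mathbf{1}_{\SZ}\|^2+2\ve+o(1)\big).
\]
The theorem follows from \eqref{eq:V} on taking $\ve$ small in terms of $K$.

\subsection{Passage to Sharp Intervals}

Let $\mu$, $T$, and $H$ be as in Theorem \ref{thm:main}. Put $\mu'=0.999\mu$ and $\varPi=T^{\mu'}$, so that $\varPi\CL=o(H)$. For $|t-T|\leqslant H$,
\[
\int_{|T'-T|\leqslant H+\varPi\CL}\exp\big(-(t-T')^2/\varPi^2\big)\nd T'\geqslant(1-o(1))\sqrt{\pi}\varPi.
\]
Apply Theorem \ref{thm:smooth} with $(\mu',T')$ in place of $(\mu,T)$, and integrate over $T'$. The count in Theorem \ref{thm:main} is then at most
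\[
(1+o(1))\frac{15.95}{\mu'K}\cdot\frac{q}{6}\cdot2HT.
\]
As $15.95/0.999<16$, this proves Theorem \ref{thm:main}.

\subsection{Proof of the Corollaries}

For $q\geqslant5$, every cusp form of weight $4$ on $\Gamma_0(q)$ is new, and the dimension formula gives $\#\SH_4=\lfloor q/4\rfloor\geqslant(q-3)/4$. Use Theorem \ref{thm:main} with $\mu=1$ and $H=T/3$, and sum over dyadic intervals. We obtain
\[
\#\{f\in\SZ(\SH_4):t_f\leqslant T\}\leqslant\frac{64}{q-3}\cdot\frac{qT^2}{12}+O(1).
\]
By \eqref{eq:Weyl}, the lower limit in Corollary \ref{cor:PS} is at least $1-2/(q+1)-64/(q-3)$, which proves the first assertion. If $f$ satisfies \eqref{eq:PS}, then the value of the convolution at $s_f$ is a non-zero linear form in $Q$. Countably many hyperplanes have measure zero, and the second assertion follows.

For Corollary \ref{cor:single}, suppose that there were $K=\lceil64/\mu\rceil\leqslant65/\mu$ exceptions. Their special values would then all vanish for a proportion at least $1-65/131>1/2$ of the newforms in the interval. But Theorem \ref{thm:main} bounds this proportion by $q/(4(q-1))+o(1)\leqslant1/2+o(1)$.

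\section{Preliminaries}\label{sec:prelim}

\subsection{Hecke Eigenvalues}

The numbers $\lambda_f(n)$ and $\lambda_Q(n)$ are real. We have $\lambda_f(n)\ll n^{1/2+\ve}$ uniformly in $f$, and Deligne's bound $|\lambda_Q(p)|\leqslant2$. For $(rn,q)=1$,
\begin{equation}\label{eq:Hecke}
\lambda_f(r)\lambda_f(n)=\sum_{d|(r,n)}\lambda_f(rn/d^2).
\end{equation}
For $p\neq q$, with $\lambda=\lambda_Q(p)$ and $\lambda'=\lambda_f(p)$,
\begin{equation}\label{eq:local}
\sum_{j=0}^\infty\lambda_Q(p^j)\lambda_f(p^j)u^j=\frac{1-u^2}{1-\lambda\lambda'u+(\lambda^2+\lambda'^2-2)u^2-\lambda\lambda'u^3+u^4}.
\end{equation}
If $\lambda,\lambda'\in[-2,2]$, all the zeros and poles of the right side lie on $|u|=1$.

Wilton's bound (see \cite[Theorem 5.3]{Iw-Topics}) states that, uniformly in real $\theta$,
\begin{equation}\label{eq:Wilton}
\sum_{n\leqslant X}\lambda_Q(n)e(n\theta)\ll X^{1/2}\log2X.
\end{equation}

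\subsection{The Kuznetsov Formula}

Let $h(t)$ be even, entire, and rapidly decreasing in horizontal strips. For $m,n\geqslant1$ (see \cite[Theorem 9.3]{Iw-Spectral}),
\begin{multline}\label{eq:Kuz}
\sum_f\frac{h(t_f)}{\cosh\pi t_f}\rho_f(m)\overline{\rho_f(n)}+\sum_{\mathfrak a}\int_{-\infty}^\infty h(t)\rho_{\mathfrak a}(m,t)\overline{\rho_{\mathfrak a}(n,t)}\,\nd t\\
=\frac{\delta_{m,n}}{\pi^2}\int_{-\infty}^\infty h(t)\tanh(\pi t)t\,\nd t+\sum_{q|c}\frac{S(m,n;c)}{c}\CH\Big(\frac{4\pi\sqrt{mn}}{c}\Big),
\end{multline}
where
\begin{equation}\label{eq:H}
\CH(x)=\frac{2i}{\pi}\int_{-\infty}^\infty h(t)J_{2it}(x)\frac{t\,\nd t}{\cosh\pi t}.
\end{equation}
Here $f$ runs over an orthonormal basis of cusp forms containing $\SB$, and the $\rho_{\mathfrak a}(n,t)$ are suitably normalized coefficients of the Eisenstein series at the two cusps. We shall use only the positivity of their contribution. The Kloosterman sums obey Weil's bound
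\begin{equation}\label{eq:Weil}
S(m,n;c)\ll(m,n,c)^{1/2}c^{1/2+\ve}.
\end{equation}

\subsection{Rankin--Selberg $L$-functions}

The function $L(s,Q\otimes f)$ has polynomial growth in vertical strips, conductor $q^2$, and root number $1$ (see \cite{Jacquet,Luo-Annals}). Explicitly,
\begin{equation}\label{eq:FE}
L(s,Q\otimes f)=\gamma(s)L(1-s,Q\otimes f),
\end{equation}
where
\begin{equation}\label{eq:gamma}
\gamma(s_f-w)=\Big(\frac{q}{4\pi^2}\Big)^{2w-2it_f}\frac{\Gamma(k/2+w)\Gamma(k/2+w-2it_f)}{\Gamma(k/2-w)\Gamma(k/2-w+2it_f)}.
\end{equation}

For $Q,Q'\in\SH_k$, the function $L(s,Q\otimes Q')$ has a simple pole at $s=1$ if $Q=Q'$. Otherwise it is holomorphic and non-zero there (see \cite{Ogg}). Taking logarithms, we find a constant $c_{Q,Q'}$ such that
\begin{equation}\label{eq:orth}
\sum_p\frac{\lambda_Q(p)\lambda_{Q'}(p)}{p^{1+s}}=\delta_{Q,Q'}\log\frac1s+c_{Q,Q'}+o(1)\qquad(s\to0,\ \mathrm{Re}(s)>0).
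\end{equation}

We also need the Vinogradov--Korobov bounds \cite[Theorem 8.29]{IK}, in the weak form
\begin{equation}\label{eq:zeta}
\frac{\zeta'}{\zeta}(\sigma+it),\ \frac1{\zeta(\sigma+it)}\ll(\log|t|)^{3/4}\qquad(\sigma\geqslant1,\ |t|\geqslant3).
\end{equation}

\subsection{Symmetric Squares}

Let
\[
S_f(s)=\sum_{(l,q)=1}\frac{\lambda_f(l^2)}{l^s}.
\]
This is $L(s,\mathrm{Sym}^2f)/\zeta(2s)$ with the Euler factor at $q$ removed. It is holomorphic for $\mathrm{Re}(s)\geqslant1/2$ by \cite{GJ}. In that region, for $t_f\geqslant1$, the convexity bound (see \cite{XLi}) gives
\begin{equation}\label{eq:convex}
S_f(s)\ll|s|^2t_f^{1/2+\ve}.
\end{equation}
By Rankin--Selberg unfolding, $\omega_f\sum_{n\geqslant1}\lambda_f(n)^2n^{-s}$ has residue $12/(\pi^2(q+1))$ at $s=1$. The series equals $\zeta(s)S_f(s)(1-q^{-s})/(1-q^{-1-s})$, and therefore
\begin{equation}\label{eq:omega}
S_f(1)=\frac{12}{\pi^2q\,\omega_f}.
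\end{equation}

\section{More on the Bessel Integral}

As in \cite{Qi-Secondary}, we absorb the twist at the special point into the test function. For $y>0$, let
\[
h(t)=\phi(t)y^{it}+\phi(-t)y^{-it},
\]
and denote the integral \eqref{eq:H} by $\CH(x,y)$. Similar integrals are analyzed in \cite{Luo-LS,Young}. Define
\[
\kappa(v)=\frac4{\pi^2}\int_{-\infty}^\infty\phi(t)e^{2itv}t\,\nd t=\frac{4\varPi}{\pi^{3/2}}(T+i\varPi^2v)\exp(2iTv-\varPi^2v^2).
\]
Note that $\int|\kappa|\ll T$. All derivatives of $\phi(t)(\tanh\pi t-1)t$ have $L^1$-norm $O(T^{-A})$, so
\begin{equation}\label{eq:tanh}
\frac4{\pi^2}\int_{-\infty}^\infty\phi(t)e^{2itv}\tanh(\pi t)t\,\nd t=\kappa(v)+O\Big(\frac{T^{-A}}{1+v^2}\Big).
\end{equation}

\begin{lem}\label{lem:Bessel}
The following hold uniformly for $x,y>0$.
\begin{enumerate}
\item[(i)] $\displaystyle\CH(x,y)=\int_{-\infty}^\infty\kappa(v)\cos\big(x\cosh(v-\tfrac12\log y)\big)\nd v+O(T^{-A})$.
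\item[(ii)] If $x|\sinh(v-\frac12\log y)|\leqslant T$ for all $|v|\leqslant\CL/\varPi$, then $\CH(x,y)\ll T^{-A}$.
\item[(iii)] $\CH(x,y)\ll\varPi T\big(x(y^{1/2}+y^{-1/2})\big)^{3/4}$.
\item[(iv)] $\CH(x,y)\ll\varPi Tx^{-1/2}+T^{-A}$.
\end{enumerate}
\end{lem}

\begin{proof}
The Mehler--Sonine formula \cite[\S6.21]{Watson} gives
\[
J_{2it}(x)-J_{-2it}(x)=\frac{2\sinh\pi t}{\pi i}\int_{-\infty}^\infty\cos(x\cosh v)e^{2itv}\nd v.
\]
Since $h$ is even, it follows that
\[
\CH(x,y)=\frac4{\pi^2}\int_{-\infty}^\infty\phi(t)y^{it}\tanh(\pi t)t\int_{-\infty}^\infty\cos(x\cosh v)e^{2itv}\nd v\,\nd t.
\]
The truncations of the inner integral are $O_x(1+|t|)$, so we may change the order of integration. Now (i) follows from \eqref{eq:tanh}.

For (ii), restrict the integral in (i) to $|v|\leqslant\CL/\varPi$, at a negligible cost, and move the path up by $i/\varPi$. At a point $v+i\sigma$ with $0\leqslant\sigma\leqslant1/\varPi$, the cosine is at most $e^{T\sigma}$ in modulus. So the integrand is $O(\varPi T\CL\exp(-T\sigma-\varPi^2v^2))$, which is negligible on all three new sides.

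For (iii), move the contour in \eqref{eq:H} to $\mathrm{Re}(it)=3/8$. On this line, Poisson's integral \cite[\S3.3]{Watson} and Stirling's formula give $J_{2it}(x)/\cosh\pi t\ll x^{3/4}$.

Finally, (iv) follows from (i) by the second derivative test. Indeed, the phases $2Tv\pm x\cosh(v-\frac12\log y)$ have second derivative at least $x$ in modulus, while $\kappa(v)e^{-2iTv}$ has supremum and total variation $O(\varPi T)$.
\end{proof}

\section{Proof of Theorem \ref{thm:mean}: the Mean Value Theorem}

\subsection{An Inequality from the Kuznetsov Formula}

Consider a finite sum
\begin{equation}\label{eq:P}
P(f)=\sum_jc_j\lambda_f(n_j)\xi_j^{-it_f},
\end{equation}
in which $n_j$, $\xi_j^{\pm1}$, and $\sum|c_j|$ are all bounded by a fixed power of $T$. For each pair $(j,j')$, apply \eqref{eq:Kuz} to $(n_j,n_{j'})$, using the test function of the last section with $y=y_{jj'}=\xi_{j'}/\xi_j$. Multiply by $c_j\bar c_{j'}$ and sum.

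A cusp form with $t_f$ real contributes
\[
\frac1{\cosh\pi t_f}\sum_\pm\phi(\pm t_f)\Big|\sum_jc_j\rho_f(n_j)\xi_j^{\mp it_f}\Big|^2\geqslant0,
\]
and the Eisenstein contribution is non-negative for the same reason. There are at most finitely many exceptional eigenvalues, and for these $\phi(\pm t_f)$ is exponentially small. Consequently,
\begin{equation}\label{eq:DO}
\frac{2\varPi T}{\pi^{3/2}}\|P\|^2\leqslant|\mathcal{D}|+|\mathcal{O}|+O(1),
\end{equation}
where, by \eqref{eq:tanh},
\begin{align*}
\mathcal{D}&=\frac12\sum_{n_j=n_{j'}}c_j\bar c_{j'}\,\kappa\big(\tfrac12\log y_{jj'}\big),\\
\mathcal{O}&=\sum_{j,j'}c_j\bar c_{j'}\sum_{q|c}\frac{S(n_j,n_{j'};c)}{c}\CH\Big(\frac{4\pi\sqrt{n_jn_{j'}}}{c},y_{jj'}\Big).
\end{align*}
By \eqref{eq:Weil} and Lemma \ref{lem:Bessel} (iii), we may truncate the $c$-sum at a sufficiently large power of $T$. After this, the errors $O(T^{-A})$ in Lemma \ref{lem:Bessel} are harmless.

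\subsection{Expansion of the Mollified Sums}

Put $N=T^{1+\eta}$ and $Y=T^{\delta}$. Let $P$ be the function inside the norm in \eqref{eq:mean1}, \eqref{eq:mean2}, or \eqref{eq:mean3}, with $\tau=0$ in the first two cases.

By \eqref{eq:local}, $\nu_{Q,f}(p^j)$ is a linear combination of the $\lambda_f(p^i)$, $i\leqslant\min\{j,2\}$, with bounded coefficients. Both here and below, the coefficients do not depend on $f$. Also, $\Omega$ is a linear combination of the $\lambda_f(l)$ with $l|l_0$, for a fixed integer $l_0$ prime to $q$. So \eqref{eq:Hecke} yields
\[
\Omega\,\nu_{Q,f}(m)=\sum_{r|l_0m}c_Q(m,r)\lambda_f(r),\qquad c_Q(m,r)\ll m^{\ve}.
\]
One more use of \eqref{eq:Hecke} brings $P$ into the form \eqref{eq:P}, namely
\begin{equation}\label{eq:blocks}
P(f)=\sum_\iota g_\iota\sum_{n\leqslant N}x_\iota(n)\lambda_f(\alpha_\iota n)(\beta_\iota n)^{-it_f}.
\end{equation}
The index $\iota$ runs over the quadruples $(Q,m,r,d)$ with $m\leqslant Y$, $(m,q)=1$, and $d\,|\,r\,|\,l_0m$. For such $\iota$,
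\[
g_\iota=\frac{c_Q(m,r)}{\sqrt m}b\Big(\frac{\log m}{\CL}\Big),\qquad x_\iota(n)=\mathbf{1}_{d|n,\,q\nmid n}\frac{\lambda_Q(n)}{\sqrt n}a_\tau\Big(\frac{\log n}{\CL}\Big),\qquad\alpha_\iota=\frac r{d^2}.
\]
We have $\beta_\iota=m$ in the cases \eqref{eq:mean1} and \eqref{eq:mean3}, and $\beta_\iota=1/m$ in the case \eqref{eq:mean2}. In \eqref{eq:mean1}, the term $-K\Omega$ adds $O(1)$ further indices, for which $g_\iota\ll1$, $\alpha_\iota|l_0$, $\beta_\iota=1$, and $x_\iota$ is the indicator function of $n=1$.

We record four properties of \eqref{eq:blocks}.
\begin{enumerate}
\item[(a)] $\sum_\iota|g_\iota|\ll Y^{1/2}T^{\ve}$.
\item[(b)] $\sum_nx_\iota(n)e(n\theta)\ll(1+|\tau|)T^{\ve}$, uniformly in real $\theta$.
\item[(c)] $\alpha_\iota\beta_\iota\cdot\alpha_{\iota'}/\beta_{\iota'}\ll Y^2$ for any two indices.
\item[(d)] The numbers $l_0\beta_\iota/\alpha_\iota$ are positive integers of size $O(Y^2)$ in the cases \eqref{eq:mean1} and \eqref{eq:mean3}. In the case \eqref{eq:mean2}, the same is true of $l_0\alpha_\iota/\beta_\iota$.
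\end{enumerate}
For (b), detect the conditions $d|n$ and $q\nmid n$ by additive characters, and apply \eqref{eq:Wilton} with partial summation. The other three follow directly from $d\,|\,r\,|\,l_0m$ and $m\leqslant Y$.

\subsection{The Off-diagonal Term}

Take a term $(\iota,n)$ from $P$ and a term $(\iota',n')$ from $\bar P$. The argument of the cosine in Lemma \ref{lem:Bessel} (i) becomes
\[
\frac{2\pi}{c}\sqrt{\alpha_\iota\alpha_{\iota'}}\bigg(ne^{v}\sqrt{\frac{\beta_\iota}{\beta_{\iota'}}}+n'e^{-v}\sqrt{\frac{\beta_{\iota'}}{\beta_\iota}}\bigg).
\]
By (c), this is $O(NY/c)$ for $|v|\leqslant1$. Since $|\sinh|\leqslant\cosh$, Lemma \ref{lem:Bessel} (ii) restricts the moduli to $c\ll NY/T$.

The displayed phase is linear in $n$ and in $n'$. Hence, once the Kloosterman sum is opened and the cosine is written in exponentials, the sums over $n$ and $n'$ separate, and each is bounded by (b). Using (a) and $\int|\kappa|\ll T$, we get
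\[
\mathcal{O}\ll\frac{NY}{T}\cdot T\cdot Y(1+|\tau|)^2T^{\ve}=(1+|\tau|)^2T^{1+\eta+2\delta+\ve}.
\]

\subsection{The Diagonal Term}

Suppose that $\alpha_\iota n=\alpha_{\iota'}n'$. Then $y=\beta_{\iota'}n'/(\beta_\iota n)$ is a quotient of two of the integers in (d). If $y\neq1$, it follows that $\varPi|\log y|\gg\varPi/Y^2\gg T^{\eta}$, and $\kappa(\frac12\log y)$ is negligible. If $y=1$, the weight is $\frac12\kappa(0)=2\varPi T/\pi^{3/2}$.

Let $\mathbf{P}$ be the random variable obtained from \eqref{eq:blocks} on replacing $\lambda_f(n)$ by $\BX(n)$ and $\xi^{-it_f}$ by $\BU(\xi)$. The orthonormality in Definition \ref{defn:model}, together with \eqref{eq:DO}, now gives
\begin{equation}\label{eq:model}
\|P\|^2\leqslant\BE|\mathbf{P}|^2+O\big((1+|\tau|)^2T^{\eta+2\delta-\mu+\ve}\big).
\end{equation}
Define $\BD_Q=\BD_Q(a)$ and $\BM_Q=\BM_Q(b)$ by the same replacement. Since $\BX$ obeys the Hecke relations, $\mathbf{P}$ is built from $\BD_Q$, $\BM_Q$, and $\Omega$ exactly as $P$ was built from $D_Q$, $M_Q$, and $\Omega$.

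\subsection{Evaluation of the Euler Products}

\begin{lem}\label{lem:model}
Let $Q,Q'\in\SH_k$ and $V=V(a,b)$. As $T\to\infty$,
\begin{align}
\BE\big(\Omega^2\,\BD_Q\BM_Q\big)&\to\BE\,\Omega^2,\label{eq:E1}\\
\BE\big(\Omega^2\,\BD_Q\BM_Q\overline{\BD_{Q'}\BM_{Q'}}\big)&\to(1+\delta_{Q,Q'}V)\,\BE\,\Omega^2,\label{eq:E2}\\
\BE\big(\Omega^2\,\BD_Q\overline{\BM_Q}\,\overline{\BD_{Q'}}\BM_{Q'}\big)&\to\delta_{Q,Q'}(1+V)\,\BE\,\Omega^2.\label{eq:E3}
\end{align}
Moreover, $\BE|\Omega\,\BD_Q(a_\tau)\BM_Q|^2\ll(1+|\tau|)^{2B}$ for an absolute constant $B\geqslant1$.
\end{lem}

\begin{proof}
There are Schwartz functions $\hat a$ and $\hat b$ such that
\[
a(x)=\int_{-\infty}^\infty\hat a(u)e^{-wx}\nd u,\qquad b(y)=\int_{-\infty}^\infty\hat b(v)e^{-zy}\nd v,
\]
where $w=1+iu$ and $z=1+iv$. All primes below are different from $q$. Put
\[
\BD_{Q,p}(w)=\sum_{j=0}^\infty\frac{\lambda_Q(p^j)\BX(p^j)\BU(p)^j}{p^{j(1/2+w/\CL)}},\qquad\BR_p=\frac{\BD_{Q,p}(w)}{\BD_{Q,p}(z)},\qquad\BR_p^*=\frac{\BD_{Q,p}(w)}{\overline{\BD_{Q,p}(z)}}.
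\]
For any $X\geqslant T^2$, the supports of $a$ and $b$ ensure that
\begin{equation}\label{eq:Fourier}
\BD_Q\BM_Q=\iint\hat a(u)\hat b(v)\prod_{p\leqslant X}\BR_p\,\nd u\,\nd v.
\end{equation}
The same formula with $\overline{\hat b(v)}$ and $\BR_p^*$ represents $\BD_Q\overline{\BM_Q}$. We mark with a prime the analogous objects formed from $Q'$, $w'$, $z'$.

\emph{Local estimates.} Let $d_p=p^{-w/\CL}-p^{-z/\CL}$ and $\Theta=|w|+|z|$. Then
\[
|d_p|\leqslant p^{-1/\CL}\min\{2,\Theta\log p/\CL\}.
\]
Splitting at $\log p=\CL/\Theta$ and $\log p=\CL$, we deduce from Mertens' estimates that
\[
\sum_p|d_p|^2/p\ll\log\Theta.
\]
By \eqref{eq:local},
\[
\log\BD_{Q,p}(w)=\sum_{j=1}^\infty\frac{\mathbf{c}_j\BU(p)^j}{j\,p^{j(1/2+w/\CL)}},\qquad|\mathbf{c}_j|\leqslant6,\quad\mathbf{c}_1=\lambda_Q(p)\BX(p),
\]
where the $\mathbf{c}_j$ are functions of $\BX(p)$. Therefore $\BE\,\BR_p=1$, and
\[
\BR_p=1+\lambda_Q(p)\BX(p)\BU(p)d_p/\sqrt p+O(|d_p|/p).
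\]
Since $\BE\,\BR_p\overline{\BR_p'}=1+\BE(\BR_p-1)\overline{(\BR_p'-1)}$, it follows that
\begin{equation}\label{eq:localE}
\BE\,\BR_p\overline{\BR_p'}=1+\frac{\lambda_Q(p)\lambda_{Q'}(p)}{p}d_p\overline{d_p'}+O\bigg(\frac{|d_pd_p'|}{p^{3/2}}\bigg).
\end{equation}
All these implied constants are absolute. In particular, for any set $S$ of primes,
\begin{equation}\label{eq:dom}
\prod_{p\in S}\BE|\BR_p|^2=\prod_{p\in S}\BE|\BR_p^*|^2\leqslant\Theta^{2B}.
\end{equation}
Replacing $a$ by $a_\tau$ only translates $\hat a$, so \eqref{eq:Fourier} and \eqref{eq:dom} prove the last assertion of the lemma. By Cauchy--Schwarz, \eqref{eq:dom} also allows dominated convergence. We may thus compute the three limits with $w,z,w',z'$ fixed.

\emph{Proof of \eqref{eq:E1} and \eqref{eq:E2}.} Suppose that $\Omega$ involves only primes $p\leqslant p_0$. For these primes, $\BR_p\to1$ uniformly as $T\to\infty$. By independence and $\int\hat a=\int\hat b=1$, this gives \eqref{eq:E1}.

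For \eqref{eq:E2}, first let $X\to\infty$. By \eqref{eq:localE},
\[
\prod_{p>p_0}\BE\,\BR_p\overline{\BR_p'}=\exp\bigg(\sum_p\frac{\lambda_Q(p)\lambda_{Q'}(p)}{p}d_p\overline{d_p'}+o(1)\bigg).
\]
Expand $d_p\overline{d_p'}$ into four terms, and apply \eqref{eq:orth} to each. The constants $c_{Q,Q'}$ cancel. So the limit is $1$ if $Q\neq Q'$, while for $Q=Q'$ it is
\[
\frac{(w+\bar z')(z+\bar w')}{(w+\bar w')(z+\bar z')}=1+\frac{(w-z)(\bar w'-\bar z')}{(w+\bar w')(z+\bar z')}.
\]
The last fraction equals
\[
\int_0^\infty\!\!\int_0^\infty(w-z)e^{-wx-zy}\,\overline{(w'-z')e^{-w'x-z'y}}\,\nd x\,\nd y,
\]
and
\[
\iint\hat a(u)\hat b(v)(w-z)e^{-wx-zy}\nd u\,\nd v=a(x)b'(y)-a'(x)b(y).
\]
This proves \eqref{eq:E2}.

\emph{Proof of \eqref{eq:E3}.} The case $Q=Q'$ is contained in \eqref{eq:E2}, so let $Q\neq Q'$. For fixed $p$, the product $\BR_p^*\overline{\BR_p'^{*}}$ tends uniformly to $\exp(2i\vartheta_p)$, where
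\begin{align*}
\vartheta_p&=\mathrm{Im}\big(\log\BD_{Q,p}(0)-\log\BD_{Q',p}(0)\big)\\
&=(\lambda_Q(p)-\lambda_{Q'}(p))\BX(p)\,\mathrm{Im}\,\BU(p)/\sqrt p+O(1/p).
\end{align*}
As $\BE\,\vartheta_p=0$, we have
\[
e_p:=\BE\exp(2i\vartheta_p)=1-\frac{(\lambda_Q(p)-\lambda_{Q'}(p))^2}{p}+O(p^{-3/2}).
\]
Fix $p_1>p_0$, and use \eqref{eq:dom} for the primes outside $(p_0,p_1]$. This shows that
\[
\limsup_{T\to\infty}\Big|\BE\Big(\Omega^2\prod_{p\leqslant X}\BR_p^*\overline{\BR_p'^{*}}\Big)\Big|\ll(\Theta\Theta')^B\prod_{p_0<p\leqslant p_1}|e_p|,
\]
uniformly in $p_1$. By \eqref{eq:orth}, the series $\sum(\lambda_Q(p)-\lambda_{Q'}(p))^2/p$ diverges. Hence the right side tends to $0$ as $p_1\to\infty$, and \eqref{eq:E3} follows.
\end{proof}

To finish, expand $\BE|\mathbf{P}|^2$ in \eqref{eq:model} as a sum over pairs $(Q,Q')$. By Lemma \ref{lem:model}, a pair contributes $\delta_{Q,Q'}V\,\BE\,\Omega^2+o(1)$ in the case \eqref{eq:mean1}, and $\delta_{Q,Q'}(1+V)\BE\,\Omega^2+o(1)$ in the case \eqref{eq:mean2}. The last assertion of the lemma gives \eqref{eq:mean3}. Since $\eta+2\delta<\mu$, Theorem \ref{thm:mean} is proved.

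\subsection{Proof of Lemma \ref{lem:weight}}\label{sec:weight}

We return to \eqref{eq:DO}, now with every $\xi_j=1$. By Lemma \ref{lem:Bessel} (ii), a pair $(m,n)$ involves only the moduli $c\ll\sqrt{mn}\,\CL/(\varPi T)$. By Lemma \ref{lem:Bessel} (iv) and \eqref{eq:Weil}, the sum over these moduli is
\[
\ll\frac{\varPi T^{1+\ve}}{(mn)^{1/4}}\sum_{c\ll\sqrt{mn}\,\CL/(\varPi T)}(m,c)^{1/2}+T^{-A}\ll(mn)^{1/4}T^{2\ve}.
\]
Hence, for sums whose length and coefficients are bounded by a fixed power of $T$,
\begin{equation}\label{eq:untwisted}
\Big\|\sum_nc_n\lambda_f(n)\Big\|^2\leqslant\sum_n|c_n|^2+O\bigg(\frac{T^{\ve}}{\varPi T}\Big(1+\sum_n|c_n|n^{1/4}\Big)^2\bigg).
\end{equation}
In particular, $\|1\|\leqslant1+o(1)$.

Let $W$ be smooth, with $0\leqslant W\leqslant1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $X=T^{1+\mu/2}$. Apply Mellin inversion, move the contour to $\mathrm{Re}(s)=1/2$, and use \eqref{eq:convex}. For $|t_f-T|\leqslant T/2$ we obtain
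\[
S_f(1)=\sum_{(l,q)=1}\frac{\lambda_f(l^2)}{l}W(l/X)+O(T^{-\mu/5}).
\]

Given $\ve$, choose $p_0\geqslant\ve^{-2}+1$, and let
\[
\mathbf{S}=\prod_{\substack{p\leqslant p_0\\p\neq q}}\sum_{j=0}^\infty\frac{\BX(p^{2j})}{p^j}=\prod_{\substack{p\leqslant p_0\\p\neq q}}\frac{1+1/p}{(1+1/p)^2-\BX(p)^2/p}.
\]
This is a positive continuous function of finitely many variables in $[-2,2]$, and $\BE\,\mathbf{S}=1$. By the Weierstrass theorem, there is a real polynomial $\Omega$ with $|\Omega^2-\mathbf{S}|\leqslant\ve$. Then $\BE\,\Omega^2\leqslant1+\ve$, and by orthonormality
\[
\bigg(\BE\Big|\sum_{(l,q)=1}\frac{\BX(l^2)}{l}W(l/X)-\Omega^2\Big|^2\bigg)^{1/2}\leqslant\Big(\sum_{l>p_0}\frac1{l^2}\Big)^{1/2}+\ve\leqslant2\ve.
\]
Write the difference on the left as $\sum c_n\BX(n)$. Then $\sum|c_n|^2\leqslant4\ve^2$ and $\sum|c_n|n^{1/4}\ll X^{1/2}$, so the error term in \eqref{eq:untwisted} is $O(T^{-\mu/3})$. In view of \eqref{eq:omega}, the lemma follows.

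\begin{thebibliography}{Luo3}

\bibitem[BH]{BH}
E.~Bombieri and D.~A. Hejhal. On the distribution of zeros of linear combinations of Euler products. \emph{Duke Math. J.}, 80:821--862, 1995.

\bibitem[DI]{DI}
J.-M. Deshouillers and H.~Iwaniec. The nonvanishing of Rankin--Selberg zeta-functions at special points. In \emph{The Selberg Trace Formula and Related Topics}, Contemp. Math., vol.~53, 51--95. Amer. Math. Soc., 1986.

\bibitem[GJ]{GJ}
S.~Gelbart and H.~Jacquet. A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 11:471--542, 1978.

\bibitem[GT]{GT}
B.~Green and T.~Tao. Linear equations in primes. \emph{Ann. of Math.}, 171:1753--1850, 2010.

\bibitem[Iw1]{Iw-Topics}
H.~Iwaniec. \emph{Topics in Classical Automorphic Forms}. Amer. Math. Soc., 1997.

\bibitem[Iw2]{Iw-Spectral}
H.~Iwaniec. \emph{Spectral Methods of Automorphic Forms}, 2nd ed. Amer. Math. Soc., 2002.

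\bibitem[IK]{IK}
H.~Iwaniec and E.~Kowalski. \emph{Analytic Number Theory}. Amer. Math. Soc., 2004.

\bibitem[Jac]{Jacquet}
H.~Jacquet. \emph{Automorphic Forms on $\mathrm{GL}(2)$, Part II}. Lecture Notes in Math., vol.~278. Springer, 1972.

\bibitem[KM]{KM}
E.~Kowalski and P.~Michel. The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions. \emph{Duke Math. J.}, 100:503--542, 1999.

\bibitem[LiL]{LLi}
L.~Li. The second moment of Rankin--Selberg $L$-functions at special points. arXiv:2612.44767.

\bibitem[LiX]{XLi}
X.~Li. Upper bounds on $L$-functions at the edge of the critical strip. \emph{Int. Math. Res. Not.}, 2010(4):727--755.

\bibitem[Luo1]{Luo-Duke}
W.~Luo. On the nonvanishing of Rankin--Selberg $L$-functions. \emph{Duke Math. J.}, 69:411--425, 1993.

\bibitem[Luo2]{Luo-LS}
W.~Luo. The spectral mean value for linear forms in twisted coefficients of cusp forms. \emph{Acta Arith.}, 70:377--391, 1995.

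\bibitem[Luo3]{Luo-Annals}
W.~Luo. Nonvanishing of $L$-values and the Weyl law. \emph{Ann. of Math.}, 154:477--502, 2001.

\bibitem[Ogg]{Ogg}
A.~P. Ogg. On a convolution of $L$-series. \emph{Invent. Math.}, 7:297--312, 1969.

\bibitem[PS1]{PS-1}
R.~S. Phillips and P.~Sarnak. On cusp forms for co-finite subgroups of $\mathrm{PSL}(2,\mathbb{R})$. \emph{Invent. Math.}, 80:339--364, 1985.

\bibitem[PS2]{PS-2}
R.~S. Phillips and P.~Sarnak. Perturbation theory for the Laplacian on automorphic functions. \emph{J. Amer. Math. Soc.}, 5:1--32, 1992.

\bibitem[Qi1]{Qi-RS}
Z.~Qi. On the effective non-vanishing of Rankin--Selberg $L$-functions at special points. Preprint, 2025.

\bibitem[Qi2]{Qi-Secondary}
Z.~Qi. Secondary term for the mean value of Maass special $L$-values. arXiv:2512.24028.

\bibitem[QQ]{Qi-Qiao}
Z.~Qi and R.~Qiao. Luo's spectral large sieve inequality on short intervals. arXiv:2608.29558.

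\bibitem[Wat]{Watson}
G.~N. Watson. \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed. Cambridge Univ. Press, 1944.

\bibitem[You]{Young}
M.~P. Young. The second moment of $\mathrm{GL}(3)\times\mathrm{GL}(2)$ $L$-functions at special points. \emph{Math. Ann.}, 356:1005--1028, 2013.

\end{thebibliography}

\end{document}
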